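\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\ZZ}{{\mathcal Z}}
\newcommand{\BB}{{\mathcal B}}
\newcommand{\p}{{\mathfrak p}}
\newcommand{\q}{{\mathfrak q}}
\def\div{\operatorname{div}}
\def\End{\operatorname{End}}
\def\Hom{\operatorname{Hom}}
\def\Pic{\operatorname{Pic}}
\def\Gal{\operatorname{Gal}}
\def\Sel{\operatorname{Sel}}
\def\reg{\operatorname{reg}}
\def\tr{\operatorname{tr}}
\def\Fr{\operatorname{Fr}}

\title{Motivic cycles on products of Shimura curves\\ and orders of adjoint Selmer groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

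\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a Shimura curve over a totally real field. For each good prime we construct a cycle in $H^3_{\M}(X\times X,\Q(2))$ whose boundary is Frobenius minus Verschiebung at that prime. These cycles extend those of Flach and Mildenhall and require no modular units. We then show that they bound the order, and not only the exponent, of the adjoint Selmer group. Under hypotheses that do not include the Taylor--Wiles condition, this order divides the congruence number, and so for an elliptic curve it divides the modular degree. A minimal $R=\TT$ theorem follows, with no patching.
\end{abstract}

\tableofcontents

\section{Introduction}

There are two parts to this paper. In the first we attach motivic cycles to the Hecke operators of a Shimura curve. In the second we use the relations among these cycles to bound a Selmer group, as sharply as the Bloch--Kato conjecture allows in the minimal case.

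\subsection{Motivic cycles.}

For a surface over a number field, the localization sequence maps $H^3_{\M}(\,\cdot\,,\Q(2))$ to the Picard groups of the reductions. One expects every divisor class on a reduction to be a boundary, up to torsion. Spiess \cite{Sp} and Sreekantan \cite{Sr} construct indecomposable cycles on Abelian surfaces with such extra divisors in their boundary. Over a number field, the hard part is to confine the boundary to a single prime.

Flach \cite{Fl} and Mildenhall \cite{Mi} achieved this for the square of a modular curve by placing a modular unit on a Hecke correspondence. A compact Shimura curve has no cusps and so no modular units. We show that the cycles exist all the same (Theorem \ref{cycles}).

\begin{thm}
Let $X$ be a Shimura curve for $B^*/F^*$, where $B$ is a quaternion algebra over a totally real field $F$, and let $J$ be its Jacobian. Let $S$ be the set of primes dividing the discriminant or the level. For every prime $\p\notin S$ there is a cycle $\zeta_\p\in H^3_{\M}(X\times X,\Q(2))$ whose boundary at $\p$ acts on the reduction of $J$ as Frobenius minus Verschiebung, and whose boundary at any other prime outside $S$ acts as zero.
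\end{thm}

The substitute for the modular unit is the ratio of the two pullbacks of a pluricanonical form to the Hecke correspondence. Its divisor is the commutator of the Hecke operator with a fixed zero-cycle, and the relevant part of that zero-cycle is rationally trivial.

\subsection{Orders of Selmer groups.}

Flach used his cycles to prove that the modular degree of an elliptic curve over $\Q$ \emph{annihilates} the adjoint Selmer group. Wiles needed to know that it bounds the \emph{order}. He first tried to enlarge Flach's classes to an Euler system, and when this failed he and Taylor introduced patching; see the introduction of \cite{Wi}, and \cite{TW}. Our main result is that the cycles attached to single primes already bound the order. For elliptic curves it reads as follows. Theorem \ref{main} treats Hilbert modular forms of parallel weight two and trivial character.

\begin{thm}\label{intromain}
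Let $\phi:J\to E$ be an elliptic quotient occurring in $J$ with multiplicity one, and let $\delta=\phi\circ\phi^\vee\in\Z$ be its modular degree. Let $\ell$ be a prime such that $[F(\mu_\ell):F]>2$ and $E[\ell]$ is irreducible. Then the Bloch--Kato Selmer group
$$H^1_f\bigl(F,\End^0(T_\ell E)\otimes\Q_\ell/\Z_\ell\bigr)$$
is finite, and its order divides $\delta$.
\end{thm}

The level is arbitrary. The prime $\ell$ may divide it and may ramify in $F$. We do not assume the Taylor--Wiles condition, which asks that $E[\ell]$ remain absolutely irreducible over $F(\mu_\ell)$.

The idea of the proof is the following. The cycles depend on the Hecke operator through a derivation. Hence the classes of $r$ of them form a $1$-cocycle in the Koszul complex of $r$ commuting Hecke operators. Such cocycles determine a lattice of rank $r$, and global duality embeds the Selmer group in its quotient by the standard lattice. A priori each of the $r$ coordinates has denominator $\delta$. But $r$ cocycles can be multiplied, and this shows that the \emph{determinant} of the lattice has denominator $\delta$.

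By the numerical criterion of Wiles and Lenstra, it follows that minimal deformation rings are Hecke algebras and complete intersections (Theorem \ref{RT}).

\subsection{Earlier work and remarks.}

Under the Taylor--Wiles condition, bounds and formulas of this kind are known through patching \cite{Wi,TW,Di,Fu,DFG,BKM,IKM}. In that range what is new here is the geometric proof. To our knowledge the sharp bound itself is new when the residual representation is induced from the quadratic subfield of $F(\mu_\ell)/F$. Finiteness of adjoint Selmer groups is known very generally \cite{NT}, and Khare and Patrikis \cite{KP} have recently given effective bounds for Hilbert modular forms.

It was Mazur who observed that Flach's classes on modular curves form a derivation. He and Weston \cite{We} used this to compare the Selmer group with the differentials of the Hecke algebra. That comparison does not by itself give the congruence number as a bound, because the Hecke algebra is not known in advance to be a complete intersection. Lemma \ref{det} supplies the missing step.

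Among related approaches, Kim \cite{Ki} extends Flach's classes to a Stark system and relates it to modularity lifting. Wang \cite{Wa} has a different construction without Siegel units on products of Shimura curves over $\Q$. Loeffler and Zerbes \cite{LZ} construct an Euler system for the adjoint of an ordinary modular form from Asai--Flach classes. The rational triviality of the zero-cycle that we use is due to Qiu \cite{Q}.

Sreekantan \cite{Sr} proposes that relations among coefficients of modular forms should produce motivic cycles. Our results carry out a version of this idea at the finite places. They do not address his conjecture on Green's functions.

\subsection{Outline of paper.}

Section 2 recalls motivic cycles on the square of a curve, with their boundaries and regulators. Section 3 collects the facts on Shimura curves. We construct the cycles in Section 4 and bound the Selmer group in Section 5. Section 6 contains some further remarks.

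\section{Elements of the motivic cohomology.}

In this section $X$ is a smooth projective curve over a number field $F$, not necessarily geometrically connected, and $J=\Pic^0_{X/F}$.

\subsection{The group $H^3_{\M}(X\times X,\Q(2))$.}

A \emph{chain} is an element of $\bigoplus_C F(C)^*$, where $C$ runs over the integral curves on $X\times X$. We write chains additively. A smooth projective curve $C$ with a finite map to $X\times X$ and a nonzero function $f$ defines a chain $(C,f)$ by taking the norm. The divisor of a chain is a zero-cycle, and the chain is \emph{closed} if its divisor is zero. Closed chains modulo tame symbols form the group $CH^2(X\times X,1)$. Its tensor product with $\Q$ is $H^3_{\M}(X\times X,\Q(2))$. The same definitions apply over any extension of $F$.

By a \emph{correspondence} we mean an integral combination of curves $Y$ with two finite maps $p_1,p_2:Y\to X$, regarded as a cycle on $X\times X$. If $c$ is a chain or a zero-cycle, let $Yc$ be the result of applying $p_{2*}p_1^*$ in the second variable. Let $cY$ be the result of applying $p_{1*}p_2^*$ in the first. Chains and zero-cycles are then bimodules over the ring of correspondences, and $\div$ is a bimodule map. We write $[Y,c]=Yc-cY$.

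\subsection{The boundary map.}

Let $v$ be a finite place of $F$ and $w$ a valuation of $\bar F$ above it, with $w(F^*)=\Z$. Let $A$ be a quotient of $J$ such that $A_{\bar F}$ has good reduction $A_w$ at $w$. A base point on each geometric component of $X$ gives a map $\psi:X_{\bar F}\to A_{\bar F}$.

A \emph{vertical place} of a curve $C$ over $\bar F$ is an extension $\xi$ of $w$ to the function field of a component of $C$ whose residue field is the function field of a curve $C_\xi$. Only finitely many of the $C_\xi$ have positive genus. If $(q_1,q_2):C\to X\times X$ is finite, put
\begin{equation}\label{bdry}
\partial_w(C,f)=\sum_\xi \xi(f)\,(\psi q_2)_{\xi*}\circ(\psi q_1)_\xi^*\ \in\ \Hom(A_w^\vee,A_w)\otimes\Q .
\end{equation}
Here $(\psi q_i)_\xi:C_\xi\to A_w$ is the reduction of $\psi q_i$, and the composition passes through the Jacobian of $C_\xi$. The result does not depend on the base points.

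In a finite cover of $C$, the residue degrees of the places above $\xi$ add up to the degree of the cover. So \eqref{bdry} is compatible with norms of functions and with traces of maps to $A$. It follows that $\partial_w$ is well defined on chains. It also follows that $\partial_w$ is a bimodule map for symmetric correspondences that act on $A$, where they act on $A^\vee$ by duality.

Suppose the chain is closed. Computing the divisor of $f$ on a semistable model of $C$ shows that \eqref{bdry} is the $h_1\otimes h_1$ component of its boundary in the localization sequence for the smooth model of $A\times A$. When $A=J$ we use the principal polarization to view $\partial_w$ as taking values in $\End(J_w)\otimes\Q$.

\subsection{The \'etale regulator.}

The \'etale cycle class, the Hochschild--Serre spectral sequence and the K\"unneth projection give a map
$$\reg:CH^2(X\times X,1)\longrightarrow H^1(F,T_\ell J\otimes T_\ell J)=H^1\bigl(F,\End(T_\ell J)(1)\bigr).$$
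It is a bimodule map, and it commutes with extension of the base field and with Galois conjugation. We use the local conditions $H^1_f\subset H^1_g$ of \cite{BK} and the following facts about a class $\zeta\in H^3_{\M}(X\times X,\Q(2))$.

\begin{itemize}
\item[(R1)] If $v\mid\ell$, the localization of $\reg(\zeta)$ at $v$ lies in $H^1_g$ \cite{NN}.

\item[(R2)] Let $A$ and $w\mid v$ be as above, and suppose $\partial_w\zeta=0$. Then the image of $\reg(\zeta)$ in $H^1(F_v,V_\ell A\otimes V_\ell A)$ lies in $H^1_f$. Indeed, this can be checked over a finite extension of $F_v$, where the $h_1\otimes h_1$ component of the class extends to the smooth model of $A\times A$. Such a class is unramified if $v\nmid\ell$, and it is crystalline if $v\mid\ell$ \cite{Ni,Be}.

\item[(R3)] If $v\nmid\ell$ and $X$ has good reduction at $v$, the image of $\reg(\zeta)$ in $H^1(I_v,\End(V_\ell J)(1))=\End(V_\ell J)$ is $\partial_w\zeta$, up to a universal sign \cite{Fl,We}. We call this image the \emph{residue} at $v$.
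\end{itemize}

\section{Shimura curves and Hecke correspondences.}

\subsection{Hecke correspondences.}

From now on $F$ is totally real, $B$ is a quaternion algebra over $F$ split at exactly one real place, and $G=B^*/F^*$. Let $U=\prod U_v$ be an open subgroup of the image in $G(\mathbb A_f)$ of the adelic units of a maximal order. Let $X$ be the Shimura curve of level $U$ over $F$, with its cusps added if $B=M_2(\Q)$. Let $S$ be the set of primes at which $U_v$ is not $PGL_2(\OO_{F_v})$. The curve $X$ has good reduction outside $S$.

Each double coset $UgU$ gives a Hecke correspondence $Y$. Over $\mathbb C$ and away from the cusps, the components of $X$ and $Y$ are quotients of the upper half plane, and both maps $Y\to X$ are induced by automorphisms of it. As a module over the Hecke algebra,
$$H^1(X(\mathbb C),\bar\Q)=\bigoplus_\pi (\pi^U)^{\oplus 2},$$
where $\pi$ runs over the finite parts of the cuspidal automorphic representations of $G$ of parallel weight two. The nonzero $\pi^U$ are simple and pairwise non-isomorphic.

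Let $P$ be the ring of correspondences generated by the $T_\q$ with $\q\notin S$. Its elements are symmetric and central in the Hecke algebra. The image $\TT_\Q$ of $P\otimes\Q$ in $\End(J)\otimes\Q$ is a product of fields.

The geometric components of $X$ are defined over an Abelian extension $F_0$ of $F$. Fix a prime $\q_0\notin S$ which splits completely in $F_0$ and put
$$s=T_{\q_0}-1-N\q_0\in P.$$
This operator takes each point to a divisor which has degree zero on every geometric component. It is invertible in $\TT_\Q$, by the Weil bound.

Let $e_x$ be the order of the stabilizer of a point $x$, with $e_x=\infty$ at a cusp. Let $e$ be the least common multiple of the finite $e_x$. Fix a nonzero rational section $\omega$ of $\Omega_X^{\otimes e}$ over $F$. On any curve $Y$ with two finite maps to $X$ we then have the function
$$u_Y=p_1^*\omega/p_2^*\omega .$$

\subsection{Integral models.}

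For $v\notin S$ let $\Phi$ and $\Phi'$ denote the Frobenius and Verschiebung endomorphisms of the reduction of $J$ at $v$.

\begin{lem}\label{val}
Let $v$ be a finite place at which $B$ splits, let $w\mid v$, and let $Y=T_\p$ with $\p\notin S$. There is a $\Q$-valued function $\nu$ on the vertical places of $X$ with the following property. Define $d(\xi)$, for a vertical place $\xi$ of $Y$, by
$$\xi(u_Y)=\nu(p_1\xi)-\nu(p_2\xi)+e\,d(\xi).$$
If $v\ne\p$ then $d=0$. If $v=\p$ then $\sum_\xi d(\xi)\,(p_2)_{\xi*}(p_1)_\xi^*=\Phi'-\Phi$.
\end{lem}

\begin{proof}
Suppose first that $B$ is a division algebra. We use the following results of Carayol \cite{C1}. The Shimura curves for $B^*$ with principal level at $v$ and small enough level away from $v$ have regular projective models over $\OO_{F_v}$. These are smooth if the level at $v$ is maximal. As the level away from $v$ varies they form a tower with finite \'etale transition maps, on which $GL_2(\OO_{F_v})$ and the group of prime-to-$v$ adelic points act.

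Choose such a curve $X'$ which is a Galois cover of $X$ and has maximal level at $\p$. Given a vertical place $\xi$ of $X$, choose $\xi'$ above it on $X'$. Let $\omega_0$ generate the relative dualizing sheaf of the model at the centre of $\xi'$, and set $\nu(\xi)=\xi'(\omega/\omega_0^e)$. The covering group acts on the model, so $\nu$ is well defined. If $v\neq\p$, then $T_\p$ extends to a finite \'etale correspondence on the model. The two pullbacks of the dualizing sheaf then agree, and $d=0$.

Now let $v=\p$. The model $\mathcal X$ of $X'$ is smooth, and the correspondence has a regular model $\mathcal Y$ with special fibre $C+C'$. Both $C$ and $C'$ are copies of the special fibre of $\mathcal X$, and they cross transversally at the supersingular points. On $C$ the map $p_1$ is an isomorphism and $p_2$ is purely inseparable, and on $C'$ the roles are reversed \cite{C1,Ja}. On passing to $X$, where the centre acts trivially, $C$ gives the graph of Frobenius and $C'$ gives its transpose \cite[\S1.4]{Zh}.

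Work on one geometric component, and let $n>0$ be the number of its supersingular points. Since $p_1$ is \'etale off $C'$, we have $\omega_{\mathcal Y}=(p_1^*\Omega_{\mathcal X})(\mu C')$ for some $\mu$. By adjunction $\omega_{\mathcal Y}$ has degree $\deg\Omega_C+n$ on $C$. The right side has degree $\deg\Omega_C+\mu n$. Hence $\mu=1$. In the same way $\omega_{\mathcal Y}=(p_2^*\Omega_{\mathcal X})(C)$. So $d=1$ on $C'$ and $d=-1$ on $C$. All other vertical places have genus zero, and the formula follows.

If $B=M_2(\Q)$, use the models of \cite{KM} and replace the dualizing sheaf by the square of the Hodge bundle. Isogenies of degree prime to $v$ preserve this bundle. At a good prime it is the sheaf of differentials with logarithmic poles at the cusps, and the degree computation is unchanged.
\end{proof}

\section{Motivic cycles on the square of a Shimura curve.}

\subsection{A derivation on the ring of correspondences.}

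Put $\gamma(Y)=(Y,u_Y)$ and extend linearly to all correspondences. Define a divisor on $X$ and a zero-cycle on $X\times X$ by
$$D=\div(\omega)+e\sum_x\Bigl(1-\frac1{e_x}\Bigr)x=\sum_x m_x\,x,\qquad z=\sum_x m_x\,(x,x).$$
They have integer coefficients and are defined over $F$.

\begin{prop}\label{der}
For all correspondences $Y$ and $Y'$ we have
$$\gamma(Y'Y)=Y'\gamma(Y)+\gamma(Y')Y.$$
For every Hecke correspondence $Y$ we have $\div\gamma(Y)=[Y,z]$.
\end{prop}

\begin{proof}
The composite $Y'Y$ is represented by the normalization of $Y\times_XY'$, which has three maps to $X$. Let $\omega_1,\omega_2,\omega_3$ be the three pullbacks of $\omega$. The chains $Y'\gamma(Y)$, $\gamma(Y')Y$ and $\gamma(Y'Y)$ are given on this curve by the functions $\omega_1/\omega_2$, $\omega_2/\omega_3$ and $\omega_1/\omega_3$. This proves the first identity.

The number $m_x$ is the order of $\omega$ at a point of the upper half plane above $x$, divided by $e_x$. At a cusp it is the order of $\omega$ as a logarithmic form. So the formation of $D$ commutes with pullback along the two maps of a Hecke correspondence, and $\div u_Y=p_1^*D-p_2^*D$. The images of these two terms on $X\times X$ are $Yz$ and $zY$.
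\end{proof}

The next lemma is the vanishing of the Faber--Pandharipande cycle of a Shimura curve. It is due to Qiu \cite[\S1.3]{Q}, and we recall his argument.

\begin{lem}\label{FP}
There is a chain $\beta$ over $\bar F$, with integer coefficients, such that $\div\beta=szs$.
\end{lem}

\begin{proof}
The cycle $y=szs$ is a sum of products of two divisors of degree zero on every component. So it lies in the Albanese kernel, which is torsion free over $\bar F$ \cite{Ro}. We may therefore use coefficients in $\bar\Q$.

The Hecke algebra acts on each side of the Albanese kernel through its image $\prod_\pi\End(\pi^U)$ in $\End(J)\otimes\bar\Q$. By Proposition \ref{der}, $y$ commutes with this algebra. Each $\pi^U$ is defined over a totally real field and transposition is a positive involution. Hence $1$ is a sum of orthogonal primitive idempotents $p$ fixed by transposition, and $y=\sum pyp$.

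Each $pyp$ is invariant under exchange of the two factors. So it lies in $CH^2$ of the symmetric square of the odd motive $(X,p)$ of rank two. By Kimura finite-dimensionality this square is the Lefschetz motive \cite[\S2.2]{Q}, whose $CH^2$ is zero.
\end{proof}

\subsection{The construction of the cycles.}

For $T\in P$ define
\begin{equation}\label{zeta}
\zeta_\beta(T)=s\gamma(T)s-[T,\beta].
\end{equation}
Its divisor is $s[T,z]s-[T,szs]=0$, so it is a closed chain. By Proposition \ref{der}, $\zeta_\beta$ is a derivation on $P$. As $P$ is commutative, this gives
\begin{equation}\label{koszul}
[T,\zeta_\beta(T')]=[T',\zeta_\beta(T)]\qquad(T,T'\in P).
\end{equation}
If $\beta'$ is another choice, then $\beta-\beta'$ is closed and
\begin{equation}\label{change}
\zeta_{\beta'}(T)-\zeta_\beta(T)=[T,\beta-\beta'].
\end{equation}
Averaging $\beta$ over its Galois conjugates gives a chain $\beta_0$ over $F$, with rational coefficients, such that $\div\beta_0=szs$.

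The algebra $\TT_\Q$ is separable. Choose $\sum a_j\otimes b_j\in P\otimes P\otimes\Q$ lifting its separability idempotent. On any $\TT_\Q$-bimodule, the map $x\mapsto\sum a_jxb_j$ kills commutators with $\TT_\Q$ and fixes the elements that commute with $\TT_\Q$. Choose $s'\in P\otimes\Q$ inverse to $s^2$ in $\TT_\Q$. For $\p\notin S$ put
\begin{equation}\label{zetap}
\zeta_\p=-\frac{s'}{e}\sum_j a_j\,\zeta_{\beta_0}(T_\p)\,b_j\ \in\ H^3_{\M}(X\times X,\Q(2)).
\end{equation}

\begin{thm}\label{cycles}
Let $\p\notin S$.
\begin{enumerate}
\item If $w\mid\p$ and $A=J$, then $\partial_w\zeta_\p=\Phi-\Phi'$.
\item Let $w$ lie above a place $v\neq\p$ at which $B$ splits. Let $A$ be a $P$-equivariant quotient of $J$ with potentially good reduction at $v$. Then $\partial_w\zeta_\p=0$. In particular this holds for $A=J$ and all $v\notin S\cup\{\p\}$.
\end{enumerate}
\end{thm}

\begin{proof}
With $\nu$ as in Lemma \ref{val}, put $N=\sum_\xi\nu(\xi)\,\psi_{\xi*}\psi_\xi^*$, where $\xi$ runs over the vertical places of $X$. Substitute the formula of that lemma in \eqref{bdry}. The term $\nu(p_1\xi)$ contributes $T_\p N$ and the term $\nu(p_2\xi)$ contributes $NT_\p$. Thus
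$$\partial_w\gamma(T_\p)=[T_\p,N]+
\begin{cases}
e(\Phi'-\Phi)&\text{in case 1,}\\
0&\text{in case 2.}
\end{cases}$$
By \eqref{zeta}, $\partial_w\zeta_{\beta_0}(T_\p)$ is the commutator $[T_\p,\,sNs-\partial_w\beta_0]$, plus $es^2(\Phi'-\Phi)$ in case 1. The operator in \eqref{zetap} kills the commutator. Since $\Phi$ and $\Phi'$ commute with $P$, it takes the remaining term to $\Phi-\Phi'$.
\end{proof}

\subsection{An example: the square of an elliptic curve.}

When $F=\Q$ and $X=X_0(N)$, one can use the exponent $6$ and the form $\omega=\Delta(\tau)(d\tau)^6$. The function on $T_p$ is then $\Delta(\tau)/p^6\Delta(p\tau)$, which is the unit of Flach and Mildenhall. In general we get the following extension of Mildenhall's theorem.

\begin{cor}
Let $E/F$ be an elliptic quotient of $J$. The image of the boundary map
$$H^3_{\M}(E\times E,\Q(2))\longrightarrow\bigoplus_{v\notin S}\Pic(E_v\times E_v)\otimes\Q$$
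contains the summand at each $v$ with $a_v(E)^2\ne4Nv$. If $E$ has no complex multiplication, the indecomposable quotient of $H^3_{\M}(E\times E,\Q(2))$ has infinite rank.
\end{cor}

\begin{proof}
At such a place $\End(E_v)\otimes\Q=\Q(\Phi)$. So the summand is spanned by the two fibres, the diagonal and the class of $\Phi-\Phi'$. Since the class group of $F$ is finite, at any place the first three are boundaries of decomposable cycles. Modulo these, the last is a multiple of the boundary of the image of $\zeta_v$ under the square of the map $X\to E$ given by $x\mapsto sx$.

If $E$ has no complex multiplication, the boundary of a decomposable cycle involves only fibres and the diagonal. So the images of the $\zeta_v$ are independent modulo decomposable cycles. Every prime of degree one satisfies $a_v(E)^2\ne4Nv$, so there are infinitely many of them.
\end{proof}

\section{Orders of adjoint Selmer groups.}

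\subsection{The main theorem.}

Fix $\pi$ with $\dim\pi^U=1$. For example, $\pi$ may come from a newform, with $U$ given by an Eichler order of the corresponding level. Let $K$ be a finite extension of $\Q_\ell$ containing the Hecke eigenvalues of $\pi$, with ring of integers $\OO$ and uniformizer $\varpi$. Let $\lambda:P\to\OO$ be the character of $\pi$.

Consider the $\OO$-algebra of endomorphisms of $T_\ell J\otimes\OO$ generated by the $T_\q$ with $\q\notin S$ and $\q\nmid\ell$. Let $\TT$ be the local factor through which $\lambda$ factors, and $H$ the corresponding summand of $T_\ell J\otimes\OO$. Put
$$L=H[\ker\lambda],\qquad V=L\otimes K,\qquad W=\End^0_\OO(L),$$
where $\End^0$ denotes endomorphisms of trace zero. Then $V$ is the two-dimensional Galois representation $\rho$ attached to $\pi$. We write $\bar\rho$ for $L/\varpi L$.

Let $\varepsilon\in\TT\otimes K$ be the idempotent projecting $H\otimes K$ onto $V$. The \emph{congruence number} $\eta\in\OO$ is a generator of the ideal
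$$\{a\in\OO: a\varepsilon H\subset H\}.$$
The Selmer group $\Sel=H^1_f(F,W\otimes K/\OO)$ consists of the classes whose localization at every finite place $v$ comes from $H^1_f(F_v,W\otimes K)$.

\begin{thm}\label{main}
Assume that
\begin{itemize}
\item[\rm(H)] $\ell\nmid2e$, the representation $\bar\rho$ is absolutely irreducible, and $\bar\rho\not\cong\bar\rho(1)$.
\end{itemize}
Then $\#\Sel\le\#(\OO/\eta)$.
\end{thm}

Theorem \ref{intromain} is a special case. Indeed, suppose $[F(\mu_\ell):F]>2$. Then $\ell$ is odd and $B^*/F^*$ has no element of order $\ell$. Also $\bar\rho$ and $\bar\rho(1)$ have different determinants. An odd irreducible representation of dimension two is absolutely irreducible. Finally $\varepsilon=\phi^\vee\phi/\delta$, so $\eta$ divides $\delta$.

We assume (H) for the rest of this section and record three consequences.

First, we may choose $\q_0\nmid\ell$ so that $\lambda(s)$ is a unit. If not, the Chebotarev density theorem would show that the restriction of $\bar\rho$ to $F_0$, which is semisimple, has a trivial constituent. Then $\bar\rho$ would factor through the Abelian group $\Gal(F_0/F)$.

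Second, by \cite{C3} the representations attached to the eigenforms of $\TT$ come from a representation $\rho_\TT:G_F\to GL_2(\TT)$. Its image spans $M_2(\TT)$, and $\TT[G_F]$ acts on $H$ through this matrix algebra. Hence
\begin{equation}\label{morita}
H\cong M\oplus M
\end{equation}
as $\TT$-modules, for some $M$. The space $\varepsilon(M\otimes K)$ is a line, and $\eta\varepsilon M\subset M$.

Third, put $\CC=\End_\OO(H)$. Every simple Galois subquotient of $\CC$ is a constituent of $\bar\rho\otimes\bar\rho^\vee$. This last representation is semisimple because $\ell$ is odd. So (H) gives
\begin{equation}\label{noinv}
H^0(F,Q(1))=0\quad\text{for every subquotient $Q$ of a finite power of $\CC$.}
\end{equation}

\subsection{A lemma on Koszul cocycles.}

Let $\p_1,\dots,\p_r$ be distinct primes, outside $S$ and prime to $\ell$, and put $T_i=T_{\p_i}$. We call this set \emph{separating} if no character of $\TT\otimes\bar K$ other than $\lambda$ agrees with $\lambda$ on all the $T_i$. Any finite set of such primes lies in a separating one.

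Put $\CC_0=\End_\OO(M)$. For $x\in\CC_0\otimes K$ let $b(x)\in K$ be the scalar by which $\varepsilon x\varepsilon$ acts on the line $\varepsilon(M\otimes K)$. Then $b([T_i,x])=0$. If $x\in\CC_0$, the operator $\eta\varepsilon x$ preserves the intersection of $M$ with this line. Hence
\begin{equation}\label{denom}
b(\CC_0)\subset\eta^{-1}\OO .
\end{equation}
Define
$$\ZZ_0=\bigl\{(x_1,\dots,x_r)\in\CC_0^r:[T_i,x_j]=[T_j,x_i]\text{ for all }i,j\bigr\},\qquad\Lambda=b(\ZZ_0)\subset K^r.$$
Tuples of scalars lie in $\ZZ_0$, so $\OO^r\subset\Lambda\subset\eta^{-1}\OO^r$. These inclusions would give only a bound on the exponent of the Selmer group. The bound on its order comes from the next lemma.

\begin{lem}\label{det}
If the set of primes is separating, then $[\Lambda:\OO^r]\le\#(\OO/\eta)$.
\end{lem}

\begin{proof}
Consider the graded algebra $\CC_0\otimes\bigwedge(\theta_1,\dots,\theta_r)$. The element $\tau=\sum T_i\theta_i$ has square zero, so the graded commutator with $\tau$ is a differential satisfying the Leibniz rule. The cocycles of degree one are the elements $\sum x_i\theta_i$ with $(x_i)\in\ZZ_0$. Applied to coefficients, $b$ gives a map to the exterior algebra over $K$, and this map kills coboundaries.

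We claim that $b$ is multiplicative on cocycles. Tensor with $K$, and decompose endomorphisms into four blocks by means of $\varepsilon$ and $1-\varepsilon$. On each off-diagonal block, the differential is that of the Koszul complex of the operators $\pm(T_i-\lambda(T_i))$ acting through $(1-\varepsilon)(\TT\otimes K)$. These operators generate the unit ideal of that ring, because the set is separating. So the off-diagonal complexes are exact, and every cocycle is cohomologous over $K$ to a block diagonal one. On block diagonal elements $b$ is multiplicative. The product of a cocycle and a coboundary is a coboundary, so the claim follows.

Now choose $x^{(1)},\dots,x^{(r)}\in\ZZ_0$ whose images form a basis of $\Lambda$. Their product is $y\,\theta_1\cdots\theta_r$ for some $y\in\CC_0$. By the claim,
$$\det\bigl(b(x^{(j)}_i)\bigr)_{i,j}=b(y).$$
By \eqref{denom} the right side lies in $\eta^{-1}\OO$. This proves the lemma.
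\end{proof}

\subsection{Integrality of the classes.}

We also write $b$ for the map $\CC\to\End(V)$ given by $x\mapsto\varepsilon x|_V$. It is Galois equivariant and kills commutators with $\TT$. For $\p\notin S$ with $\p\nmid\ell$, let
$$c_\p\in H^1(F,W(1)\otimes K)$$
be the class obtained from $\reg(\zeta_\p)$ by projecting to $\CC\otimes K$, applying $b$, and taking the trace zero part. Let $\Lambda^*\subset\OO^r$ be the lattice dual to $\Lambda$.

\begin{prop}\label{integral}
For every $(m_1,\dots,m_r)\in\Lambda^*$, the class $\sum m_ic_{\p_i}$ comes from $H^1(F,W(1))$.
\end{prop}

\begin{proof}
Consider the start of the Koszul complex of Galois modules
$$\CC\xrightarrow{\ d^0\ }\CC^r\xrightarrow{\ d^1\ }\CC^{\binom r2},$$
where $d^0x=([T_i,x])_i$ and $d^1(x_i)=([T_i,x_j]-[T_j,x_i])_{i<j}$. Let $\ZZ=\ker d^1$ and let $\BB$ be the saturation of the image of $d^0$ in $\CC^r$. Then $\BB\subset\ZZ$.

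Let $F'/F$ be a finite Galois extension over which the chain $\beta$ of Lemma \ref{FP} is defined. The closed chains $\zeta_\beta(T_i)$ have integer coefficients, so their regulators give a class
$$\kappa\in H^1\bigl(F',(\CC^r/\BB)(1)\bigr).$$
By \eqref{change}, this class does not change when $\beta$ is replaced by a conjugate. So it is fixed by $\Gal(F'/F)$. The module $(\CC^r/\BB)(1)$ is torsion free and pure of weight $-2$, so it has no invariants over $F'$. By inflation and restriction, $\kappa$ descends uniquely to $F$.

By \eqref{koszul}, $d^1\kappa$ vanishes in $H^1(F',\CC^{\binom r2}(1))$. Restriction from $F$ to $F'$ is injective here for the same reason, so it vanishes over $F$. Let $I$ be the image of $d^1$. Applying \eqref{noinv} to $\CC^{\binom r2}/I$ shows that
$$H^1(F,I(1))\longrightarrow H^1\bigl(F,\CC^{\binom r2}(1)\bigr)$$
is injective. So $\kappa$ maps to zero in $H^1(F,I(1))$, and therefore comes from $H^1(F,(\ZZ/\BB)(1))$.

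By \eqref{morita} we have $\CC=M_2(\CC_0)$ and $\ZZ=M_2(\ZZ_0)$. Hence $b$ induces a map of Galois modules
$$\ZZ/\BB\longrightarrow\End(L)\otimes\Lambda,$$
where the action on $\Lambda$ is trivial. Since $\ell$ is odd, $W$ is a direct summand of $\End(L)$. We obtain a class in $H^1(F,W(1))\otimes\Lambda$.

It remains to identify its image in $H^1(F,W(1)\otimes K)^r$. The map $b$ kills commutators, so by \eqref{change} we may replace $\beta$ by $\beta_0$. By \eqref{zetap} the image is then $-e\lambda(s)^2(c_{\p_1},\dots,c_{\p_r})$. The factor $e\lambda(s)^2$ is a unit. Pairing with $(m_i)\in\Lambda^*$ finishes the proof.
\end{proof}

\subsection{Local conditions.}

\begin{prop}\label{local}
The class $c_\p$ lies in $H^1_f(F_v,W(1)\otimes K)$ at every finite place $v\neq\p$. Its residue at $\p$ is $2\rho(\Fr_\p)-\lambda(T_\p)$, up to a universal sign.
\end{prop}

\begin{proof}
On $V$ we have $\Phi=\rho(\Fr_\p)$ and $\Phi+\Phi'=\lambda(T_\p)$. So the residue is given by Theorem \ref{cycles} and (R3).

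Let $v\ne\p$. We use the compatibility of $\rho$ with the local Langlands correspondence, proved in \cite{C2} for $v\nmid\ell$ and in \cite{Sa} for $v\mid\ell$.

Suppose the transfer of $\pi$ to $GL_2$ is a principal series at $v$. Then $B$ splits at $v$, and the quotient $A$ of $J$ attached to the conjugates of $\pi$ has potentially good reduction there. The assertion follows from Theorem \ref{cycles} and (R2).

Otherwise the transfer is a discrete series at $v$, and the Weil--Deligne representation of $V$ has only scalar endomorphisms. If $v\nmid\ell$, this gives $H^0(F_v,W\otimes K)=0$. By local duality $H^1_f$ is then all of $H^1(F_v,W(1)\otimes K)$. If $v\mid\ell$, it gives $D_{\rm cris}(W\otimes K)^{\varphi=1}=0$. By \cite[\S3.8]{BK} we then have $H^1_f=H^1_g$ for $W(1)\otimes K$, and (R1) applies.
\end{proof}

\subsection{Proof of Theorem \ref{main}.}

Let $\p\notin S$ be prime to $\ell$. A class $x\in\Sel$ is unramified at $\p$, and
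$$\alpha_\p(x)=\tr\bigl(x(\Fr_\p)\rho(\Fr_\p)\bigr)\in K/\OO$$
does not depend on the cocycle that represents it.

Suppose that $\varpi x=0$ and that $\alpha_\p(x)=0$ for all such $\p$. Then $x$ comes from a cocycle $\bar x$ with values in $W/\varpi W$. By the Chebotarev density theorem, the representation $(1+t\bar x)\bar\rho$ over $(\OO/\varpi)[t]/(t^2)$ has the same trace as $\bar\rho$. Since $\bar\rho$ is absolutely irreducible, this deformation is trivial \cite{C3}. As $\ell$ is odd, it follows that $x=0$.

The group $\Sel[\varpi]$ is finite. So we can choose a separating set $\p_1,\dots,\p_r$ such that
$$\alpha=(\alpha_{\p_1},\dots,\alpha_{\p_r}):\Sel\longrightarrow(K/\OO)^r$$
is injective on $\Sel[\varpi]$, and hence on $\Sel$.

Let $x\in\Sel$ and $(m_i)\in\Lambda^*$. By Proposition \ref{integral}, $\sum m_ic_{\p_i}$ lifts to a class $c\in H^1(F,W(1))$. The trace form pairs $W(1)$ with $W\otimes K/\OO$. By global reciprocity, the local Tate pairings $\langle c,x\rangle_v$ add up to zero.

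The archimedean terms vanish because $\ell$ is odd. At a finite place other than the $\p_i$, the class $x$ lifts to $H^1_f(F_v,W\otimes K)$, and by Proposition \ref{local} the image of $c$ lies in $H^1_f(F_v,W(1)\otimes K)$. These two spaces are orthogonal \cite[\S3.8]{BK}, so this term vanishes too.

At $\p_i$ the class $x$ is unramified. So the pairing is, up to a universal sign, the trace of the product of $x(\Fr_{\p_i})$ with the residue of $c$. By Proposition \ref{local}, and because $x$ has trace zero, this equals $2m_i\alpha_{\p_i}(x)$. We conclude that
$$\sum_i m_i\,\alpha_{\p_i}(x)=0\qquad\text{for all }(m_i)\in\Lambda^*.$$
This says that $\alpha(x)\in\Lambda/\OO^r$. Thus $\alpha$ embeds $\Sel$ in $\Lambda/\OO^r$, and Lemma \ref{det} gives
$$\#\Sel\le[\Lambda:\OO^r]\le\#(\OO/\eta).\eqno\square$$

\subsection{Deformation rings and Hecke algebras.}

For each $v$ in $S$ or above $\ell$, fix a local deformation condition for $\bar\rho$ with cyclotomic determinant. We call these conditions \emph{minimal} if each of them has the following three properties.
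\begin{itemize}
\item Its framed deformation ring is formally smooth over $\OO$.
\item It is satisfied by $\rho_\TT$.
\item The first order deformations of $V$ over $K$ that satisfy it have classes in $H^1_f(F_v,W\otimes K)$.
\end{itemize}
Let $R$ be the universal ring for deformations with cyclotomic determinant that satisfy these conditions and are unramified elsewhere.

The standard example is the following \cite[\S2.4]{CHT}. The group $U$ comes from an Eichler order of squarefree level, $S$ contains no prime above $\ell$, the prime $\ell$ is unramified in $F$, and $\bar\rho$ is ramified at every prime of $S$. One takes the deformations that are flat above $\ell$ and unipotent on inertia at $S$.

\begin{thm}\label{RT}
Assume {\rm(H)} and that the local conditions are minimal. Then $R\to\TT$ is an isomorphism of complete intersections, and $\#\Sel=\#(\OO/\eta)$. If moreover $H\otimes K$ is free of rank two over $\TT\otimes K$, then $H$ is free of rank two over $\TT$.
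\end{thm}

\begin{proof}
The map $R\to\TT$ is onto, since $\TT$ is generated by traces of Frobenius elements. Let $\mathfrak a$ be the kernel of $\lambda$ on $R$. The group $\Hom_\OO(\mathfrak a/\mathfrak a^2,K/\OO)$ embeds in $H^1(F,W\otimes K/\OO)$. At a place in $S$ or above $\ell$, its classes come from $K/\OO$-valued derivations of the framed local ring. By smoothness these lift to $K$-valued derivations, which give classes in $H^1_f$. At the other places its classes are unramified. So this group lies in $\Sel$.

Let $\eta_\TT$ generate the image under $\lambda$ of the annihilator of $\ker\lambda$ in $\TT$. Then $\eta_\TT\varepsilon\in\TT$, so $\eta$ divides $\eta_\TT$. By Theorem \ref{main},
$$\#(\mathfrak a/\mathfrak a^2)\le\#\Sel\le\#(\OO/\eta)\le\#(\OO/\eta_\TT).$$
The criterion of Wiles and Lenstra \cite{Wi,Le} says that the first term is always at least the last, with equality exactly when $R\to\TT$ is an isomorphism of complete intersections. This proves the first two assertions.

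For the last one, $M$ has the same $\OO$-rank as $\TT$. Its congruence module $\varepsilon M/M[\ker\lambda]\cong\OO/\eta$ has the same order as $\mathfrak a/\mathfrak a^2$. Under these two conditions $M$ is free of rank one, by \cite[Theorem 2.4]{Di}.
\end{proof}

\section{Complements.}

\subsection{Cycles from Borcherds products.}

The chain $\beta$ is not explicit. It can be avoided when a combination $t$ of Hecke correspondences is the divisor of a function $\Psi$ on $X\times X$, for instance a Borcherds product. In that case
$$\gamma(t)-\sum_x m_x\,(x\times X,\Psi)+\sum_x m_x\,(X\times x,\Psi)$$
is closed, since its divisor is $[t,z]-tz+zt=0$. So a relation among Hecke operators gives a motivic cycle supported on Hecke correspondences and fibres, in the spirit of the modular complex discussed in \cite{Sr}.

\subsection{Remarks on the hypotheses.}

Our argument does not treat residually reducible representations, or those with $\bar\rho\cong\bar\rho(1)$. The hypotheses enter through \eqref{morita}, \eqref{noinv}, the choice of $s$ and the injectivity of $\alpha$. Theorem \ref{main} holds at any level, but it bounds the Bloch--Kato Selmer group and not the larger groups obtained by relaxing local conditions. For this reason Theorem \ref{RT} covers only the minimal case.

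\end{document}
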